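\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\e{\varepsilon}
\def\hx{{\hat x}}
\def\hz{{\hat z}}
\def\hf{{\hat f}}
\def\hh{{\hat h}}
\def\hm{{\hat m}}
\def\hg{{\hat\gamma}}
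\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diam}{diam}

\title[Measurable rigidity of local diffeomorphisms]
{On the Measurable Rigidity of Non-uniformly Hyperbolic Local Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth area-preserving local diffeomorphisms of the $2$-torus whose inverse branches expand on average, and prove that every measure-theoretic isomorphism between two of them is a smooth conjugacy. These maps form the $C^1$-open class of Andersson, Carrasco and Saghin. The class contains maps without dominated splittings, and we show that it is dense among area-preserving non-invertible, non-expanding Anosov maps. No continuity of the isomorphism is assumed, and the Jacobians may be constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $m$ be the Lebesgue measure on $\TT^2$. Two maps $f,g:\TT^2\to\TT^2$ preserving $m$ are \emph{measurably isomorphic} if there is a measure-preserving Borel bijection $h$, between two sets of full measure, with $h\circ f=g\circ h$ almost everywhere. For the two classical kinds of hyperbolic systems, this relation is very coarse.

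\begin{thm}[\cite{O70,B75,HR02,Mi13}]\label{thm classical}
Two smooth area-preserving Anosov diffeomorphisms of $\TT^2$ with the same metric entropy are measurably isomorphic. So are two smooth expanding maps of $\TT^2$ with the same constant Jacobian.
\end{thm}

Between these two kinds lie the \emph{Anosov maps}, by which we mean non-invertible Anosov local diffeomorphisms with a non-trivial stable bundle. Recent work has shown that they are rigid in the topological category. A topological conjugacy between smooth Anosov maps of $\TT^2$ is smooth along stable leaves, by An, Gan, Gu and Shi \cite{AGGS23} when one map is linear, and by Gu and Shi \cite{GS22} in general. Gu and Xia \cite{GX26} considered a partially hyperbolic map with an expanding direction, and proved that a semi-conjugacy onto an Anosov map, homotopic to the identity, must be a conjugacy. Thus the semi-conjugacy theorems of Franks and Shub do not extend to Anosov maps.

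All these results start from a continuous map $h$. We show that, on a large open class, neither the continuity of $h$ nor any uniform hyperbolicity is needed, and that $h$ is smooth in all directions. Let $\cE$ be the space of non-invertible $C^\infty$ local diffeomorphisms of $\TT^2$ preserving $m$.

\begin{defn}[\cite{ACS25}]\label{def U}
A map $f\in\cE$ belongs to $\cU$ if there is $N\geq1$ such that
\[
\inf_{x\in\TT^2,\ |v|=1}\ \sum_{y\in f^{-N}(x)}\frac{\log|(D_yf^N)^{-1}v|}{|\det D_yf^N|}>0.
\]
\end{defn}

The set $\cU$ is $C^1$-open in $\cE$. Andersson, Carrasco and Saghin \cite{ACS25} proved that its elements have one positive and one negative Lyapunov exponent almost everywhere. They also proved that $\cU$ meets the homotopy class of every integer matrix $E=(e_{ij})$ which is not a homothety and satisfies $|\det E|/\gcd(e_{ij})>4$. Their examples have no dominated splitting, and $E$ may be expanding.

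\begin{maintheorem}\label{main smooth}
Let $f,g\in\cU$. Then every measurable isomorphism from $f$ to $g$ coincides almost everywhere with a $C^\infty$ diffeomorphism of $\TT^2$ conjugating $f$ to $g$.
\end{maintheorem}

In particular, within $\cU$, the measurable isomorphism class of a map determines its action on homology up to conjugacy, and the eigenvalues of all its periodic orbits. Non-invertibility is essential here. The natural extensions of many maps in $\cU$ are Bernoulli \cite[Theorem C]{ACS25}, and so they retain nothing but the entropy.

\begin{maincor}\label{main finite}
There are only finitely many measurable isomorphisms between two maps of $\cU$, up to null sets. In particular, the group of measurable automorphisms of $f\in\cU$ is finite. Moreover, no map of $\cU$ is measurably isomorphic to a linear endomorphism of a torus, of any dimension, with its Haar measure.
\end{maincor}

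A point is \emph{special} for an Anosov map if all its backward orbits give the same unstable direction. The next result shows that Theorem \ref{main smooth} applies to most area-preserving Anosov maps.

\begin{maintheorem}\label{main Anosov}
An Anosov map $f\in\cE$ belongs to $\cU$ if and only if it has no special point. Such maps are $C^1$-open and $C^\infty$-dense among the Anosov maps in $\cE$, and also among those with constant Jacobian.
\end{maintheorem}

\begin{rmk}
We compare Theorem \ref{main smooth} with the closest earlier work.
\begin{itemize}
\item Besides \cite{AGGS23,GS22,GX26}, the papers \cite{CV21,Mic20} give conditions for a conjugacy between Anosov maps to be smooth. The conjugacy there is assumed to be a homeomorphism.
\item The Jacobian of a non-invertible map is a measurable invariant \cite{PW72}. It underlies the results of Shub and Sullivan \cite{SS85} on expanding circle maps, for which they asked for complete measurable invariants, and those of Bruin and Hawkins \cite{BH09}. A constant Jacobian records only the degree. In that case rigidity fails for expanding maps by Theorem \ref{thm classical}, whereas it holds in $\cU$.
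\item Mihailescu \cite{Mi12} showed that linear Anosov maps are not one-sided Bernoulli; see Leuridan \cite{Le26} for a recent account of the linear case.
\item Measurable isomorphisms are known to be algebraic for horocycle flows \cite{R82} and for many higher rank actions \cite{KKS02}. Theorem \ref{main smooth} concerns an open set of single nonlinear maps with positive entropy.
\end{itemize}
Note that both maps in Theorem \ref{main smooth} are assumed to lie in $\cU$. We do not classify Anosov maps with special points, and we do not treat non-injective factor maps.
\end{rmk}

The proof regards a backward orbit as a Markov chain, and has three steps.
\begin{enumerate}[label=(\roman*)]
\item Two distinct backward orbits of $g$ cannot stay close, however their branches are matched, if the matching does not look ahead. Hence $h$ is H\"older on sets of large measure and preserves unstable manifolds.
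\item A point has many unstable curves, one for each past. At small scales $h$ therefore preserves three families of parallel lines, and this forces it to be affine along unstable manifolds.
\item The law of the unstable direction at a point is uniformly non-atomic. This bounds the slopes of $h$, and interpolation along crossing unstable curves gives smoothness everywhere.
\end{enumerate}
Several tools are borrowed. Negative powers of the distance are a standard Lyapunov function for the two-point motion of random diffeomorphisms \cite{BS88}. What we add in (i) is that, for inverse branches, the estimate survives an arbitrary matching. Step (ii) follows the classical proof that collineations are additive, and the interpolation in (iii) is modelled on Journ\'e's lemma \cite{J88}. The use of expansion on average to obtain uniform Pesin estimates comes from random dynamics \cite{DK07,DD24}.

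\vspace{8pt}\noindent
\textbf{Organization of this paper.}
Section \ref{sec pre} collects the properties of maps in $\cU$. Sections \ref{sec leaves}, \ref{sec affine} and \ref{sec smooth} carry out the three steps, proving Theorem \ref{main smooth} and Corollary \ref{main finite}. Theorem \ref{main Anosov} is proved in Section \ref{sec Anosov}. Appendix \ref{sec app} contains the uniform estimates on unstable manifolds.

\section{Preliminaries}\label{sec pre}

We write $d$ for the flat distance on $\TT^2$, and $z-x\in\RR^2$ for a shortest vector from $x$ to $z$. Angles are taken between lines. The constant $C$ may change from line to line.

\subsection{On the inverse limit space}

Let $f\in\cE$ and $J_f=|\det Df|$. The invariance of $m$ means that $\sum_{f(y)=x}1/J_f(y)=1$ for all $x$. Let
\[
\TT^2_f=\{\hx=(x_0,x_1,\dots)\ |\ f(x_{n+1})=x_n\},\qquad \hf(\hx)=(f(x_0),x_0,x_1,\dots).
\]
We call $\hx$ a \emph{past} of $x_0$. Let $\PP_x$ be the law of the Markov chain which starts at $x_0=x$ and moves to a preimage $y$ with probability $1/J_f(y)$. The measure $\hm=\int\PP_x\,dm(x)$ is the $\hf$-invariant lift of $m$. Put $A_n(\hx)=(D_{x_n}f^n)^{-1}$.

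\begin{lem}\label{lem moment}
For $f\in\cU$ there are $\alpha,\theta\in(0,1)$ and $C$ such that $\EE_x|A_nv|^{-\alpha}\leq C\theta^n|v|^{-\alpha}$ for all $x\in\TT^2$, $v\neq0$ and $n\geq0$.
\end{lem}

\begin{proof}
For $|v|=1$, the variables $\log|A_Nv|$ are uniformly bounded, with mean at least some $c>0$. Since $e^{-u}\leq1-u+u^2$ for $|u|\leq1$, we get $\EE_x|A_Nv|^{-\alpha}\leq1-c\alpha/2$ for small $\alpha$. Now iterate, using the Markov property.
\end{proof}

The \emph{natural coupling} of $\PP_x$ and $\PP_{x'}$ is the following Markov chain of pairs. If $x_n,x_n'$ are close, their preimages are paired by the local inverse branches, and we choose paired preimages with the largest possible probability. Otherwise we choose the preimages independently. Let $L\geq2$ be a Lipschitz constant for the maps under consideration and their local inverses. As $J_f$ is Lipschitz,
\begin{equation}\label{eq coupling}
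\PP\big(d(x_k,x_k')\leq L^kd(x,x')\text{ for all }k\leq n\big)\geq1-CL^nd(x,x').
\end{equation}

\subsection{Unstable manifolds}

Let $f\in\cU$, and put
\[
E^u(\hx)=\{v\ |\ A_n(\hx)v\to0\},\qquad
W^u(\hx)=\Big\{\hx'\ \Big|\ \limsup_{n\to\infty}\tfrac1n\log d(x_n,x_n')<0\Big\}.
\]
Whenever $E^u(\hx)$ is a line, let $e(\hx)$ be a unit vector in it, chosen in a Borel way. A measurable partition of $\TT^2_f$ is \emph{subordinate} if, for almost every $\hx$, the atom of $\hx$ is a bounded neighborhood of $\hx$ in $W^u(\hx)$. We recall the Pesin theory of a smooth invariant measure with one positive and one negative exponent.

\begin{prop}[{\cite[Chapters V--VII]{QXZ09}}]\label{prop Pesin}
For $\hm$-almost every $\hx$, the set $W^u(\hx)$ is an injective image of $\RR$, and projects to a $C^\infty$ immersed curve tangent to $E^u$. Subordinate partitions exist. For each of them, the conditional measure of $\hm$ on the atom of $\hx$ has a density with respect to arc length, which at $\hx'$ is proportional to
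\[
\Delta(\hx,\hx')=\lim_{n\to\infty}\frac{|A_n(\hx')e(\hx')|}{|A_n(\hx)e(\hx)|}.
\]
\end{prop}

Integrating $\Delta(\hx,\cdot)$ from $\hx$ gives the usual \emph{affine parameter} $t$ on $W^u(\hx)$. Let $\hg_\hx:\RR\to W^u(\hx)$ be the resulting parametrization and $\gamma_\hx$ its projection to $\TT^2$, with $\hg_\hx(0)=\hx$ and $\gamma_\hx'(0)=e(\hx)$. Two such parametrizations of one leaf differ by an affine map, and
\begin{equation}\label{eq linearize}
\hf(\hg_\hx(t))=\hg_{\hf\hx}(a(\hx)t),\qquad\text{where}\quad D_{x_0}f\,e(\hx)=a(\hx)e(\hf\hx).
\end{equation}
In the parameter $t$, the conditional measures are normalized restrictions of the Lebesgue measure. Together with \eqref{eq linearize} and recurrence, this shows that $\hg_\hx(t)$ avoids a given $\hm$-null set for $(\hm\times\Leb)$-almost every $(\hx,t)$.

In $\cU$ the estimates of Pesin theory are uniform in the base point. The following proposition is proved in Appendix \ref{sec app}.

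\begin{prop}\label{prop uniform}
Let $f\in\cU$. There are $\lambda\in(0,1)$, Borel sets $R_\ell\subset\TT^2_f$ and numbers $\rho_\ell>0$, for $\ell\geq1$, with the following properties.
\begin{enumerate}
\item For every $x$, the space $E^u(\hx)$ is $\PP_x$-almost surely a line, and $\PP_x\big(\angle(E^u(\hx),v)<\omega\big)\leq C\omega^{\alpha/2}$ for all $v\neq0$ and $\omega>0$.
\item For almost every $x$, we have $\PP_x(R_\ell)\geq1-C\ell^{-\alpha}$.
\item If $\hx\in R_\ell$, then $|A_n(\hx)e(\hx)|\leq C_\ell\lambda^n$. On $[-\rho_\ell,\rho_\ell]$, the curve $\gamma_\hx$ has speed in $[1/2,2]$ and $C^k$-norm at most $C_{\ell,k}$, for every $k$.
\item For every $z\in\TT^2$ and $0<w\leq r\leq\rho_\ell$,
\[
\hm\big\{\hx\in R_\ell\ |\ \gamma_\hx([-r,r])\cap B(z,w)\neq\emptyset\big\}\leq C_\ell\,rw.
\]
\end{enumerate}
\end{prop}

Given $\ell$ and $\omega>0$, call $\hx,\hx'\in R_\ell$ \emph{transverse} if $\angle(e(\hx),e(\hx'))\geq\omega$.

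\begin{lem}\label{lem cross}
There are $K,K',r_0>0$, depending on $\ell$ and $\omega$, such that the following holds.
\begin{enumerate}
\item If $\hx,\hx'$ are transverse and $d(x_0,x_0')\leq r_0$, then $\gamma_\hx(t)=\gamma_{\hx'}(t')$ for a unique pair with $|t|,|t'|\leq Kd(x_0,x_0')$. These parameters are within $K'd(x_0,x_0')^2$ of those at which the tangent lines meet.
\item For $\hx\in R_\ell$, $r\leq r_0$ and a Borel set $I\subset\RR$,
\[
\hm\big\{\hx'\text{ transverse to }\hx\ |\ d(x_0,x_0')\leq r,\ t\in I\big\}\leq K'r\Leb(I).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first item follows from the $C^2$ bounds and the inverse function theorem. It suffices to prove the second for a short interval $I\subset[-Kr,Kr]$. Apply Proposition \ref{prop uniform}(4) with $z\in\gamma_\hx(I)$, $w=3\Leb(I)$, and $Kr$ in place of $r$.
\end{proof}

\subsection{Measurable isomorphisms}\label{subsec iso}

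In Sections \ref{sec leaves}--\ref{sec smooth}, $h$ is a measurable isomorphism from $f\in\cU$ to $g\in\cU$. Objects attached to $g$ carry a superscript $g$, and constants are chosen to work for both maps.

The number $1/J_f(x)$ is the conditional probability of $x$ given $f(x)$, so $J_g\circ h=J_f$ almost everywhere. Images and preimages of null sets under $f$, $g$ and $h$ are null. After removing countably many null sets, we may thus assume that $h:X\to Y$ is a Borel bijection between sets of full measure, with $f^{-1}(X)=X$ and $g^{-1}(Y)=Y$, and that $h\circ f=g\circ h$ and $J_g\circ h=J_f$ hold everywhere on $X$. Then $h$ maps $f^{-1}(x)$ bijectively onto $g^{-1}(h(x))$. So $\hh(\hx)=(h(x_n))_{n\geq0}$ satisfies
\begin{equation}\label{eq chains}
\hh_*\PP_x=\PP^g_{h(x)},\qquad\forall\,x\in X.
\end{equation}

For random variables indexed by $r\to0$, we write $Z_r=O_P(r^j)$ if $Z_r/r^j$ is bounded in probability, and $Z_r=o_P(r^j)$ if $Z_r/r^j\to0$ in probability.

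\section{Preservation of unstable manifolds}\label{sec leaves}

The map $h$ matches the preimages of two points in a way that we do not control. For this reason the next lemma assumes nothing about the law of the second orbit.

\begin{lem}\label{lem separation}
Let $g\in\cU$. There are $\theta_1\in(0,1)$ and $C_1$ with the following property. Let $(y_n)$ and $(y_n')$ be random pasts of two points $y_0\neq y_0'$, adapted to a filtration $(\mathcal F_n)$. Assume that, given $\mathcal F_n$, the sequence $(y_{n+k})_{k\geq0}$ has law $\PP^g_{y_n}$. Then
\[
\EE\,d(y_n,y_n')^{-\alpha}\leq C_1\theta_1^n\,d(y_0,y_0')^{-\alpha}+C_1,\qquad\forall\,n\geq0.
\]
\end{lem}

\begin{proof}
Choose $N$ with $C\theta^N\leq1/4$ in Lemma \ref{lem moment}, and let $A_N=(D_{y_N}g^N)^{-1}$. By Taylor's formula for $g^N$, there is $\delta>0$ such that $d(y_N,y_N')<\delta$ implies $|A_N(y_0'-y_0)|\leq2d(y_N,y_N')$. Whichever preimage $y_N'$ is chosen, we therefore have
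\[
d(y_N,y_N')^{-\alpha}\leq2\,|A_N(y_0'-y_0)|^{-\alpha}+\delta^{-\alpha}.
\]
The right side does not involve $y_N'$, and its expectation is at most $\frac12d(y_0,y_0')^{-\alpha}+\delta^{-\alpha}$. Applying this conditionally on $\mathcal F_{jN}$ gives the lemma for multiples of $N$. The other times follow from $d(y_{n+1},y_{n+1}')\geq d(y_n,y_n')/L$.
\end{proof}

\begin{lem}\label{lem Holder}
There is $\beta>0$ such that, for every $\e>0$, the map $h$ is $\beta$-H\"older on a set $G\subset X$ with $m(G)\geq1-\e$.
\end{lem}

\begin{proof}
By Lusin's theorem, $h$ is continuous on a compact set $\Lambda\subset X$ with $m(\Lambda)\geq1-\e/20$. Let
\[
G=\Big\{x\in X\ \Big|\ \frac1{n+1}\sum_{k=0}^{n}\PP_x(x_k\notin\Lambda)\leq\frac1{20}\text{ for all }n\geq0\Big\}.
\]
Hopf's maximal inequality for the Markov operator of the chain gives $m(G)\geq1-\e$.

Let $x,x'\in G$ be at a small distance $r>0$, and let $n$ be the largest integer with $L^n\leq r^{-1/2}$. Couple their pasts naturally. There is $k\in[n/2,n]$ with $\PP(x_k\notin\Lambda)+\PP(x_k'\notin\Lambda)\leq1/5$. By \eqref{eq coupling}, with probability at least $1/2$ the points $x_k,x_k'$ lie in $\Lambda$ and are $r^{1/2}$-close. As $h|_\Lambda$ is uniformly continuous, for all small $r$ we get
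\[
\EE\,d(h(x_k),h(x_k'))^{-\alpha}\geq C_1+1.
\]
By \eqref{eq chains}, Lemma \ref{lem separation} applies to $y_j=h(x_j)$ and $y_j'=h(x_j')$. It yields
\[
d(h(x),h(x'))^\alpha\leq C_1\theta_1^{n/2}\leq Cr^{\alpha\beta},\qquad\text{where}\quad\beta=\frac{|\log\theta_1|}{4\alpha\log L}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop leaves}
Put $b(\hx)=a^g(\hh\hx)$. There are measurable functions $\psi_\hx(t)\in\RR$ and $s(\hx)>0$ such that, for almost every $(\hx,t)$,
\begin{gather}
\hh(\hg_\hx(t))=\hg^g_{\hh\hx}(\psi_\hx(t)),\label{eq psi}\\
\psi_{\hf\hx}(a(\hx)t)=b(\hx)\psi_\hx(t),\qquad s(\hf\hx)\,|a(\hx)|=|b(\hx)|\,s(\hx).\label{eq cocycle}
\end{gather}
\end{prop}

\begin{proof}
Take sets $G_j$ from Lemma \ref{lem Holder} with $\e=2^{-j}$. Let $F_j(\hx)$ be the frequency of the times $n$ with $x_n\notin G_j$. By Birkhoff's theorem, $\int F_j\,d\hm\leq2^{-j}$, so $F_j\to0$ almost everywhere. For almost every $(\hx,t)$ this convergence holds both at $\hx$ and at $\hx'=\hg_\hx(t)$.

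There is $c>0$ with $d(x_n,x_n')\leq e^{-cn}$ for large $n$. Choose $\e\in(0,1/2)$ with $L^{2\e}e^{-\beta c}<1$, and $j$ with $F_j(\hx)+F_j(\hx')<\e$. For every large $n$ there is $k\in[n,(1+2\e)n]$ with $x_k,x_k'\in G_j$. Then
\[
d(h(x_n),h(x_n'))\leq L^{k-n}d(h(x_k),h(x_k'))\leq C(L^{2\e}e^{-\beta c})^n.
\]
Thus $\hh\hx'$ lies on the unstable manifold of $\hh\hx$. This defines $\psi$, and \eqref{eq linearize} gives the first identity in \eqref{eq cocycle}. The same argument applies to $h^{-1}$.

To define $s$, take subordinate partitions $\cP$ for $f$ and $\cP^g$ for $g$, and let $\cQ=\cP\vee\hh^{-1}\cP^g$. A leaf contains at most countably many atoms with non-empty interior. By what we have just proved, the conditional measure on almost every atom of $\cP$ is therefore carried by countably many atoms of $\cQ$. The same holds for $\hh^{-1}\cP^g$. Hence the conditional measure on $\cQ(\hx)$ is the normalized restriction of each of these two conditional measures.

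Let $I(\hx)$ be the set of parameters of $\cQ(\hx)$ under $\hg_\hx$, and $I^g(\hx)$ that of $\hh\cQ(\hx)$ under $\hg^g_{\hh\hx}$. Both have finite positive measure. Put
\[
s(\hx)=\Leb(I^g(\hx))/\Leb(I(\hx)).
\]
Finer subordinate partitions give subsets $I_1\subset I$ and $I_1^g\subset I^g$. The ratios $\Leb(I_1)/\Leb(I)$ and $\Leb(I_1^g)/\Leb(I^g)$ are equal, since each is the conditional measure of the new atom in the old one. The join of two subordinate partitions is subordinate, so $s$ does not depend on $\cP$ and $\cP^g$, up to a null set. Computing $s(\hf\hx)$ with $\hf\cP$ and $\hat g\cP^g$ gives the second identity in \eqref{eq cocycle}.
\end{proof}

\section{Affine rigidity along unstable manifolds}\label{sec affine}

In this section we prove the following proposition.

\begin{prop}\label{prop affine}
There are a measurable function $\sigma:\TT^2_f\to\RR\setminus\{0\}$ and a measurable field of $2\times2$ matrices $M$ on $\TT^2$ such that, almost everywhere,
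\[
\psi_\hx(t)=\sigma(\hx)t,\qquad M(x_0)e(\hx)=\sigma(\hx)e^g(\hh\hx),\qquad|\det M(x_0)|=1.
\]
\end{prop}

\subsection{A Lipschitz estimate in probability}

By \eqref{eq cocycle}, the functions $\psi_\hx$ have the same statistics at all scales. We use this in the following form.

\begin{lem}\label{lem scale}
Let $\zeta:\TT^2_f\times\RR\to[0,\infty)$ be measurable, with $\zeta(\hf\hx,a(\hx)t)=\zeta(\hx,t)$ almost everywhere. Let the law of $(\hx,t)$ be absolutely continuous with respect to $\hm\times\Leb$. Then $\zeta(\hx,rt)=O_P(1)$. If $\zeta(\hx,rt)=o_P(1)$ for every such law, then $\zeta=0$ almost everywhere.
\end{lem}

\begin{proof}
The function $c(\hx)=\sum_{k\geq0}\lambda^{-k/2}|A_k(\hx)e(\hx)|\geq1$ is finite almost everywhere, and
\[
|a(\hx)|\,c(\hf\hx)/c(\hx)=\lambda^{-1/2}+|a(\hx)|/c(\hx).
\]
The substitution $t\mapsto c(\hx)t$ does not affect the statement. So we may assume $1<\Lambda_1\leq|a|\leq\Lambda_2$.

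The map $(\hx,t)\mapsto(\hf\hx,a(\hx)t)$ is invertible and preserves $\nu=\hm\times dt/|t|$. Each orbit with $t\neq0$ meets $\{\rho\leq|t|<\Lambda_1\rho\}$ at most once, and $\{\rho'\leq|t|<\Lambda_2\rho'\}$ at least once. Therefore
\[
\nu\{\zeta>T,\ \rho\leq|t|<\Lambda_1\rho\}\leq\nu\{\zeta>T,\ \rho'\leq|t|<\Lambda_2\rho'\},\qquad\forall\,\rho,\rho',T>0.
\]
Taking $\rho'=1$, we see that the left side tends to $0$ as $T\to\infty$, uniformly in $\rho$. Off an event of small probability, the law of $(\hx,t)$ is bounded by a multiple of $\nu$ restricted to finitely many sets $\{\rho\leq|t|<\Lambda_1\rho\}$. This gives the first assertion. For the second, fix $\rho$ and $T$ and let $\rho'\to0$.
\end{proof}

By \eqref{eq cocycle}, the lemma applies to $|\psi_\hx(t)|/(s(\hx)|t|)$. Hence, for every law as above,
\begin{equation}\label{eq tight}
\psi_\hx(rt)=O_P(r).
\end{equation}

Call a family of random points $z_r\in\TT^2$ \emph{tame} if there are a constant $C$ and events $\Omega_r$, with $\PP(\Omega_r)\to1$, such that $\PP(\Omega_r\cap\{z_r\in B\})\leq Cm(B)$ for all Borel sets $B$.

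\begin{lem}\label{lem tame}
Let $z_r$ and $z_r'$ be tame, with any joint law. If $d(z_r,z_r')=O_P(r)$, then $d(h(z_r),h(z_r'))=O_P(r)$. The same holds with $o_P$ in place of $O_P$.
\end{lem}

\begin{proof}
We first treat one particular pair.

\begin{claim}\label{claim pair}
If $x$ has law $m$ and $x'$ is uniform in $B(x,r)$, then $d(h(x),h(x'))=O_P(r)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim pair}]
Given $(x,x')$, choose independent pasts $\hx,\hx'$ with laws $\PP_x,\PP_{x'}$. Let $\Omega$ be the event that they are transverse and that $\hh\hx,\hh\hx'\in R^g_\ell$. By Proposition \ref{prop uniform}, we can choose $\ell$ and $\omega$ so that $\PP(\Omega)$ is as close to $1$ as we wish, for all $r$.

On $\Omega$, for $r\leq r_0$, the two curves meet at a point $z=\gamma_\hx(t)=\gamma_{\hx'}(t')$. By Lemma \ref{lem cross}(2), the law of $(\hx,t/r)$ restricted to $\Omega$ is bounded by $K'\,\hm\times\Leb|_{[-K,K]}$. By symmetry, so is that of $(\hx',t'/r)$. Hence \eqref{eq psi} and \eqref{eq tight} apply to both. On $\Omega$ we get
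\[
h(z)=\gamma^g_{\hh\hx}(\psi_\hx(t))=\gamma^g_{\hh\hx'}(\psi_{\hx'}(t')),\qquad\psi_\hx(t)=O_P(r),\quad\psi_{\hx'}(t')=O_P(r).
\]
So $h(x)$ and $h(x')$ are both within $O_P(r)$ of $h(z)$.
\end{proof}

Let $G(\rho,T)$ be the set of $x$ such that $d(h(x),h(x'))\leq T\rho$ for at least nine tenths of the points $x'\in B(x,\rho)$. By the claim, for every $\e>0$ there is $T$ with $m(G(\rho,T))>1-\e$ for all small $\rho$. Two discs of radius $\rho$ whose centers are within $\rho/2$ share more than half of their area. Thus
\[
z,z'\in G(\rho,T),\quad d(z,z')\leq\rho/2\quad\Longrightarrow\quad d(h(z),h(z'))\leq2T\rho.
\]
Both tame points lie in $G(\rho,T)$ with probability at least $1-2C\e-o(1)$. Now take $\rho=cr$. A large constant $c$ gives the first assertion, and an arbitrarily small $c$ gives the second.
\end{proof}

\subsection{Proof of Proposition \ref{prop affine}}

For $x\in\TT^2$ and $v,u\in\RR^2$, put
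\[
\Phi_r(v)=\frac{h(x+rv)-h(x)}{r},\qquad\partial_u\Phi_r(v)=\Phi_r(v+u)-\Phi_r(v).
\]

\begin{claim}\label{claim increment}
Let the law of $(\hx,v,t)$ be absolutely continuous with respect to $\hm\times\Leb_{\RR^2}\times\Leb_\RR$, and let $x=x_0$. Given these variables, draw a past $\hz$ of $z=x+rv$ from the natural coupling of $\PP_x$ and $\PP_z$, conditioned on $\hx$. Then
\begin{equation}\label{eq increment}
\partial_{te(\hx)}\Phi_r(v)=\frac{\psi_\hz(rt)}{r}\,e^g(\hh\hx)+o_P(1).
\end{equation}
Moreover, $F(\hz)=F(\hx)+o_P(1)$ for every measurable function $F$ on $\TT^2_f$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim increment}]
Convergence in probability survives an absolutely continuous change of law. So we may assume that $\hx,v,t$ are independent, that $\hx$ has law $\hm$, and that $v,t$ are uniform on $\{|v|\leq T\}$ and $[-T,T]$ for an arbitrary $T$. Then $\hz$ has law $\hm$ and is independent of $t$. By \eqref{eq coupling}, the distance from $\hz$ to $\hx$ in $\TT^2_f$ tends to $0$ in probability. The last assertion follows from Lusin's theorem.

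Let $z'=z+rte(\hx)$ and $z''=\gamma_\hz(rt)$. The points $x$ and $z$ have law $m$. Given $(\hx,t)$, the point $z'$ is uniform on a disc of radius $rT$ contained in $B(x,2rT)$, so its law is at most $4m$.

The point $z''$ is also tame. Indeed, fix a subordinate partition. With probability tending to $1$, the arc $\hg_\hz([-rT,rT])$ lies in the atom of $\hz$, and its speed lies in $[1/2,2]$. On each atom fix one affine parameter $u$, and let $w(u)$ be its speed. The conditional measure is a multiple of $du$. The parameter $u''$ of $z''$ is uniform on the interval of radius $rT/w(u)$ about the parameter $u$ of $z$, and $w(u'')/w(u)\in[1/2,2]$ on the event above. On this event, the density of $u''$ with respect to the conditional measure is thus at most
\[
\frac{2w(u'')}{2rT}\cdot\frac{4rT}{w(u'')}=4.
\]

Since $e(\hz)=e(\hx)+o_P(1)$, we have $d(z',z'')=o_P(r)$. By Lemma \ref{lem tame}, the images of the four points are within $O_P(r)$ of each other, and $d(h(z'),h(z''))=o_P(r)$. By \eqref{eq psi} and \eqref{eq tight},
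\[
h(z'')-h(z)=\psi_\hz(rt)\,e^g(\hh\hz)+o_P(r)=\psi_\hz(rt)\,e^g(\hh\hx)+o_P(r).
\]
This proves \eqref{eq increment}.
\end{proof}

Now let $x$ have law $m$. Given $x$, choose three independent pasts $\hx^1,\hx^2,\hx^3$ with law $\PP_x$, and write $e_i=e(\hx^i)$ and $e_i^g=e^g(\hh\hx^i)$. By Proposition \ref{prop uniform}(1) and \eqref{eq chains}, almost surely no two of the $e_i$ are parallel, and no two of the $e_i^g$ are parallel. Let $v\in\RR^2$ and $t,\tau\in\RR$ be standard Gaussian variables, independent of each other and of the pasts.

\begin{claim}\label{claim second}
We have $\partial_{te_1}\partial_{\tau e_1}\Phi_r(v)=o_P(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim second}]
Write $\tau e_1=t_2e_2+t_3e_3$. Given the pasts, $t_2$ and $t_3$ are non-zero multiples of $\tau$. We have
\[
\partial_{te_1}\partial_{\tau e_1}\Phi_r(v)=\partial_{te_1}\partial_{t_2e_2}\Phi_r(v)+\partial_{te_1}\partial_{t_3e_3}\Phi_r(v+t_2e_2).
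\]
The first term on the right can be written in two ways:
\[
\partial_{te_1}\Phi_r(v+t_2e_2)-\partial_{te_1}\Phi_r(v)=\partial_{t_2e_2}\Phi_r(v+te_1)-\partial_{t_2e_2}\Phi_r(v).
\]
In each of these four increments, the triple formed by the past, the base point and the step has an absolutely continuous law. By Claim \ref{claim increment}, the left side is within $o_P(1)$ of the line $\RR e_1^g$, and the right side is within $o_P(1)$ of $\RR e_2^g$. These lines are distinct, so the term is $o_P(1)$. The same argument, with $e_3$ in place of $e_2$, applies to the second term.
\end{proof}

Note that $\partial_{te_1}\partial_{\tau e_1}=\partial_{(t+\tau)e_1}-\partial_{te_1}-\partial_{\tau e_1}$. Apply \eqref{eq increment} to these three increments, with one and the same $\hz$ coupled to $\hx^1$. We obtain
\[
\psi_\hz(r(t+\tau))-\psi_\hz(rt)-\psi_\hz(r\tau)=o_P(r),
\]
where $\hz$ has law $\hm$ and is independent of $(t,\tau)$. By \eqref{eq cocycle}, the second part of Lemma \ref{lem scale} applies to
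\[
\zeta(\hx,t)=\int_\RR\min\Big\{1,\frac{|\psi_\hx(t+ut)-\psi_\hx(t)-\psi_\hx(ut)|}{s(\hx)|t|}\Big\}e^{-u^2}du.
\]
So, for almost every $\hx$, the measurable function $\psi_\hx$ satisfies Cauchy's additive equation for almost every pair of real numbers. Such a function is almost everywhere linear, and we write $\psi_\hx(t)=\sigma(\hx)t$. Since $\hh$ is injective, $\sigma\neq0$.

Claim \ref{claim increment}, with $F=\sigma$, now reads $\partial_{te(\hx)}\Phi_r(v)=t\sigma(\hx)e^g(\hh\hx)+o_P(1)$. Let $M$ be the matrix with $Me_i=\sigma(\hx^i)e_i^g$ for $i=1,2$. Take another independent Gaussian vector $u\in\RR^2$ and decompose it in the basis $e_1,e_2$. Adding two increments gives
\begin{equation}\label{eq derivative}
\partial_u\Phi_r(v)=Mu+o_P(1).
\end{equation}
The left side depends only on $(x,v,u)$. Hence $M$ is almost surely a function of $x$, and it satisfies the second identity of the proposition.

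Finally, there is a sequence $r\to0$ along which, for almost every $(x,v)$, the convergence in \eqref{eq derivative} holds for almost every $u$. Then $h$ maps the disc $B(x+rv,r)$, except for a subset of area $o(r^2)$, into the $o(r)$-neighborhood of an ellipse of area $\pi r^2|\det M(x)|$. As $h$ preserves $m$, we get $|\det M|\geq1$. For $h^{-1}$ the slopes are $1/\sigma$, so its matrix at $h(x)$ is $M(x)^{-1}$. Therefore $|\det M|=1$. This proves Proposition \ref{prop affine}. \qed

\section{Smoothness of the isomorphism}\label{sec smooth}

\subsection{Lipschitz continuity}

\begin{lem}\label{lem bounded}
There is $C_0\geq1$, depending only on $f$ and $g$, such that $|\sigma|\leq C_0$ almost everywhere.
\end{lem}

\begin{proof}
Let $\mu_x$ be the law of the line $E^u(\hx)$ under $\PP_x$. By \eqref{eq chains} and Proposition \ref{prop affine},
\[
M(x)_*\mu_x=\mu^g_{h(x)}\quad\text{for almost every }x.
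\]
By Proposition \ref{prop uniform}(1), there is $\omega>0$ such that all the measures $\mu_x$ and $\mu_y^g$ give mass less than $1/3$ to every arc of length $\omega$ in the projective line. A matrix with determinant $\pm1$ and sufficiently large norm maps the complement of one such arc into another. Hence $\|M\|$ is essentially bounded in terms of $\omega$, and $|\sigma(\hx)|\leq\|M(x_0)\|$.
\end{proof}

Let $R$ be the set of $\hx\in R_\ell$ such that $\hh\hx\in R^g_\ell$, $|\sigma(\hx)|\leq C_0$, and
\begin{equation}\label{eq on leaves}
h(\gamma_\hx(t))=\gamma^g_{\hh\hx}(\sigma(\hx)t)
\end{equation}
for almost every $t$. By Proposition \ref{prop uniform}(2) and \eqref{eq chains}, we can fix $\ell$, depending only on $f$ and $g$, such that $\PP_x(R)\geq1/2$ for almost every $x$.

\begin{lem}\label{lem Lipschitz}
The map $h$ coincides almost everywhere with a Lipschitz map, whose Lipschitz constant is bounded in terms of $f$ and $g$.
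\end{lem}

\begin{proof}
Fix a small $\omega$. By Proposition \ref{prop uniform}(1), for almost every $(x,x')$ the transverse pairs in $R\times R$ have positive $\PP_x\times\PP_{x'}$-measure. By Lemma \ref{lem cross}(2) and Fubini's theorem, for $(\hm\times\hm)$-almost every such pair with $d(x,x')\leq r_0$, the identity \eqref{eq on leaves} holds at the crossing point on both curves. After decreasing $r_0$ so that $C_0Kr_0\leq\rho_\ell$, we get
\[
d(h(x),h(x'))\leq2C_0(|t|+|t'|)\leq4C_0K\,d(x,x')
\]
for almost every pair with $d(x,x')\leq r_0$. The lemma follows by embedding $\TT^2$ in $\RR^4$ and mollifying the components of $h$.
\end{proof}

From now on $h$ denotes this Lipschitz map. It agrees with the original one at $\gamma_\hx(t)$ for almost every $(\hx,t)$. After removing a null set from $R$, continuity gives \eqref{eq on leaves} for all $\hx\in R$ and all $t$.

\subsection{Higher regularity}

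Let $u$ be the composition of $h$ with a $C^\infty$ real function on $\TT^2$. For $\hx\in R$, Proposition \ref{prop uniform}(3) and \eqref{eq on leaves} bound each derivative of $\gamma_\hx$ and of $u\circ\gamma_\hx$ on $[-\rho_\ell/C_0,\rho_\ell/C_0]$, uniformly in $\hx$. The set $Z=\{x\ |\ \PP_x(R)\geq1/2\}$ has full measure.

\begin{lem}\label{lem Taylor}
For every $k\geq0$ there are $C,r_1>0$ such that each $x\in Z$ has a polynomial $P$, of degree at most $k$, with $|u(z)-P(z-x)|\leq C|z-x|^{k+1}$ on $B(x,r_1)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop uniform}(1), there is $\omega>0$ with the following property. Given at most $k+2$ lines, each point of $Z$ has a past in $R$ whose unstable direction makes an angle at least $\omega$ with all of them. Fix $x\in Z$, and choose $k+1$ pasts of $x$ in $R$ which are pairwise transverse. Denote their curves by $\gamma_0,\dots,\gamma_k$, and put $e_i=\gamma_i'(0)$. All bounds below are independent of $x$.

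For $0\leq j\leq k$ we construct a polynomial $P_j$, of degree at most $j$ and with bounded coefficients, such that $u_j(z):=u(z)-P_j(z-x)=O(|z-x|^{j+1})$. By Lemma \ref{lem Lipschitz}, we can take $P_0=u(x)$.

Suppose that $P_{j-1}$ is given. The function $u_{j-1}\circ\gamma_i$ has bounded derivatives and is $O(|t|^j)$. So it equals $c_it^j+O(|t|^{j+1})$, with $c_i$ bounded. Let $Q$ be the homogeneous polynomial of degree $j$ with $Q(e_i)=c_i$ for $0\leq i\leq j$. Its coefficients are bounded, since the directions $e_i$ are $\omega$-separated. With $P_j=P_{j-1}+Q$,
\begin{equation}\label{eq on curves}
u_j(\gamma_i(t))=O(|t|^{j+1}),\qquad0\leq i\leq j.
\end{equation}

Let $z=x+rv\in Z$, with $|v|=1$ and $r>0$ small. Choose a past $\hz\in R$ of $z$ such that $e=e(\hz)$ makes an angle at least $\omega$ with $v,e_0,\dots,e_j$. By Lemma \ref{lem cross}(1), the curve $\gamma_\hz$ meets $\gamma_i([-Kr,Kr])$ at a parameter
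\[
\tau_i=-r\,\frac{\det(v,e_i)}{\det(e,e_i)}+O(r^2).
\]
Thus $\tau_i=O(r)$. For $i\neq i'$ and small $r$,
\[
|\tau_i-\tau_{i'}|=r\,\Big|\frac{\det(v,e)\det(e_i,e_{i'})}{\det(e,e_i)\det(e,e_{i'})}\Big|+O(r^2)\geq\frac r2\sin^2\omega.
\]
The function $u_j\circ\gamma_\hz$ has a bounded derivative of order $j+1$. By \eqref{eq on curves}, it is $O(r^{j+1})$ at the $j+1$ points $\tau_i$. Lagrange interpolation at these points gives $u_j(z)=u_j(\gamma_\hz(0))=O(r^{j+1})$. As $Z$ is dense and $u_j$ is continuous, the bound holds for all $z$ near $x$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main smooth}]
Let $\varphi_r$ be a standard mollifier at scale $r$. For $x\in Z$ and $P$ as in Lemma \ref{lem Taylor},
\[
D^{k+1}(u*\varphi_r)(x)=\int\big(u(z)-P(z-x)\big)D^{k+1}\varphi_r(x-z)\,dz=O(1),
\]
uniformly in $x$ and small $r$. Letting $r\to0$, we get $u\in C^k$ for every $k$. So $h$ is $C^\infty$. The same holds for the inverse isomorphism. By continuity, the two smooth maps are inverse to each other, and $h\circ f=g\circ h$ everywhere.
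\end{proof}

\begin{proof}[Proof of Corollary \ref{main finite}]
Let $h_1,h_2$ be two smooth isomorphisms from $f$ to $g$, with $h_1(x)\neq h_2(x)$ at some point $x$. Apply Lemma \ref{lem separation} to $(h_1(x_n))$ and $(h_2(x_n))$, where $\hx$ has law $\PP_x$. Letting $n\to\infty$ gives $d_{C^0}(h_1,h_2)\geq C_1^{-1/\alpha}$. By Lemma \ref{lem Lipschitz}, the set of isomorphisms is also precompact in the $C^0$ topology. Hence it is finite.

Suppose now that $h$ is a measurable isomorphism from a linear endomorphism $E$ of $\TT^k$ to $g\in\cU$. Then $|\det E|\geq2$, so there is $v\in\RR^k\setminus\ZZ^k$ with $E^{-n}v\to0$. The discussion in Subsection \ref{subsec iso} applies to $E$ as well. Let $(x_n)$ be the stationary backward chain of $E$, and $x_n'=x_n+E^{-n}v$. By Lusin's theorem, $d(h(x_n),h(x_n'))\to0$ in probability. On the other hand, Lemma \ref{lem separation}, applied conditionally on $x_0$, gives
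\[
\limsup_{n\to\infty}\PP\big(d(h(x_n),h(x_n'))<\delta\big)\leq C_1\delta^\alpha.
\]
For small $\delta$ this is a contradiction.
\end{proof}

\section{Anosov maps without special points}\label{sec Anosov}

Let $f\in\cE$ be an Anosov map. Recall that $E^u(\hx)$ is continuous on $\TT^2_f$ and transverse to the stable line $E^s(x_0)$, which is continuous on $\TT^2$. Since $\cU$ is $C^1$-open, Theorem \ref{main Anosov} follows from the next two propositions.

\begin{prop}
The map $f$ belongs to $\cU$ if and only if it has no special point.
\end{prop}

\begin{proof}
Necessity follows from Proposition \ref{prop uniform}(1). Assume that there is no special point. For a line $v$ and $\omega\geq0$, put $q_\omega(x,v)=\PP_x(\angle(E^u(\hx),v)\leq\omega)$. Since $\PP_x$ depends continuously on $x$, these functions are upper semi-continuous.

Suppose that $\max q_0>0$, and let $S$ be the compact set where the maximum is attained. It contains no pair $(x,E^s(x))$. The identity
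\[
q_0(x,v)=\sum_{f(y)=x}\frac{q_0(y,(D_yf)^{-1}v)}{J_f(y)}
\]
shows that $S$ is invariant under all inverse branches. Take $(x,v)\in S$. As $x$ is not special, it has a past with $E^u(\hx)\neq v$. Then $(x_n,A_nv)\in S$ and $\angle(A_nv,E^s(x_n))\to0$, contradicting the compactness of $S$.

Thus $q_0=0$, and $q_\omega\to0$ uniformly as $\omega\to0$ by Dini's theorem. There is $\chi>0$ such that $|A_nv|\geq c_\omega e^{\chi n}$ for unit vectors $v$ with $\angle(E^u(\hx),v)>\omega$, where $c_\omega\in(0,1)$. We always have $|A_nv|\geq L^{-n}$. With $\e=\max q_\omega$,
\[
\EE_x\log|A_nv|\geq(1-\e)\chi n-\e n\log L+\log c_\omega.
\]
This is positive if we take $\omega$ small and then $n$ large.
\end{proof}

\begin{prop}
There are area-preserving diffeomorphisms $\phi$, arbitrarily $C^\infty$-close to the identity, such that $f\circ\phi$ has no special point.
\end{prop}

\begin{proof}
Given divergence-free vector fields $V_1,\dots,V_p$ and a small $\tau\in\RR^p$, let $\phi_\tau$ be the time-one map of $\sum\tau_jV_j$, and $f_\tau=f\circ\phi_\tau$. Fix $x^*\in\TT^2$. A past $(x_n)$ of $x^*$ for $f$ continues uniquely to a past of $x$ for $f_\tau$, for $(x,\tau)$ in a ball about $(x^*,0)$. Let $\Theta(x,\tau)\in\RR/\pi\ZZ$ be its unstable direction.

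\begin{claim}\label{claim C1}
The function $\Theta$ is $C^1$, and
\[
\frac{\partial\Theta}{\partial\tau_j}(x^*,0)=\sum_{k\geq1}\Lambda_k\big(V_j(x_k),DV_j(x_k)\big),
\]
where the linear forms $\Lambda_k$ do not depend on $V_j$ and decay exponentially. If $\mathsf J$ is the rotation by $\pi/2$, then $\Lambda_k(0,\mathsf J)\neq0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim C1}]
Fix a smooth line field transverse to $E^s$. Then $\Theta$ is the limit of the smooth functions obtained by pushing this field from $x_N$ to $x_0$, as $N\to\infty$. We differentiate these functions by the chain rule. Let $s_n$ and $u_n$ be the norms of $D_{x_n}f_\tau^n$ on the stable and unstable lines. A change of direction at $x_n$ is multiplied by $O(s_n/u_n)$ on its way to $x_0$. A displacement of $x_k$ is multiplied by $O(s_k/s_n)$ on its way to $x_n$, for $n\geq k$. Their product $O(s_k/u_n)$ is summable over $0\leq k\leq n$, with exponentially small tails. So the derivatives converge uniformly.

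At $\tau=0$, varying $\tau_j$ creates at each time $k\geq1$ a displacement $-V_j(x_k)$, and a change of direction given by $DV_j(x_k)$. This gives the formula. The matrix $\mathsf J$ turns the unstable line at $x_k$ with unit speed, and $Df^k$ acts on lines by a diffeomorphism. Hence $\Lambda_k(0,\mathsf J)\neq0$.
\end{proof}

At most one preimage of $x^*$ is periodic, so we can choose a non-periodic preimage $x_1$. Take four pasts $\hx^0,\dots,\hx^3$ of $x^*$ passing through $x_1$, such that the points $x_3^i$ are distinct. No point $x_n^i$ with $n\geq1$ is periodic.

We check that $x^i_n=x^j_3$, with $n\geq1$, forces $(i,n)=(j,3)$. If $n\neq3$, applying $f^{\min(n,3)-1}$ to this equality shows that $x_1$ is periodic. If $n=3$, then $i=j$ by construction.

For $j=1,2,3$, let $V_j$ be a divergence-free field supported in $B(x_3^j,\delta)$, with $V_j(x_3^j)=0$ and $DV_j(x_3^j)=\mathsf J$. Rescaling one Hamiltonian, we can keep the $C^1$-norms bounded as $\delta\to0$. Let $\Theta_i$ correspond to $\hx^i$. By Claim \ref{claim C1} and dominated convergence, the matrix
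\[
\Big(\frac{\partial(\Theta_i-\Theta_0)}{\partial\tau_j}(x^*,0)\Big)_{1\leq i,j\leq3}
\]
tends to an invertible diagonal matrix as $\delta\to0$. For small $\delta$, the map $(\Theta_i-\Theta_0)_{i=1,2,3}$ is therefore a submersion near $(x^*,0)$.

Cover $\TT^2$ by finitely many compact neighborhoods obtained in this way, and put all the corresponding fields into one family $V_1,\dots,V_p$. For small $\tau$, the pairs $(x,\tau)$ such that $x$ is special for $f_\tau$ lie in finitely many $C^1$ submanifolds of codimension $3$ in $\TT^2\times\RR^p$. These have dimension $p-1$, so their projections to $\RR^p$ are null. Almost every small $\tau$ gives the required diffeomorphism.
\end{proof}

\appendix

\section{Uniform estimates on unstable manifolds}\label{sec app}

In this appendix we prove Proposition \ref{prop uniform}.

\subsection{Regular pasts}

Fix $\chi>0$ with $\theta e^{\alpha\chi}<1$. Put $\kappa=\chi/100$, $\lambda=e^{-\chi/3}$ and $\ell_n=\ell e^{\kappa n}$. For a unit vector $v$, call $\hx$ \emph{$(v,\ell)$-regular} if
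\[
|A_{n+k}v|\geq\ell_n^{-1}e^{\chi k}|A_nv|,\qquad\forall\,n,k\geq0.
\]
By Lemma \ref{lem moment} and the Markov property, for every $x$ the $\PP_x$-probability that this fails is at most $\sum_{n,k}C\ell_n^{-\alpha}(\theta e^{\alpha\chi})^k\leq C\ell^{-\alpha}$. Let $R_\ell$ be the set of $((1,0),\ell)$-regular pasts, intersected with a Borel set of full measure on which Proposition \ref{prop Pesin} applies. This gives (2).

Let $\hx$ be $(v,\ell)$-regular. Put $v_n=A_nv/|A_nv|$, choose a unit vector $w_n\perp v_n$, and write
\[
(D_{x_{n+1}}f)^{-1}v_n=a_nv_{n+1},\qquad(D_{x_{n+1}}f)^{-1}w_n=c_nv_{n+1}+b_nw_{n+1}.
\]
The numbers $a_n^{\pm1}$, $b_n^{\pm1}$ and $c_n$ are bounded, and $|a_nb_n|=1/J_f(x_{n+1})\leq1$. Hence
\[
|b_n\cdots b_{n+k-1}|\leq(a_n\cdots a_{n+k-1})^{-1}\leq\ell_ne^{-\chi k}.
\]
Define
\[
u_n=-\sum_{k\geq0}\frac{b_n\cdots b_{n+k-1}}{a_n\cdots a_{n+k-1}}\cdot\frac{c_{n+k}}{a_{n+k}},\qquad e_n=w_n+u_nv_n.
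\]
Then $|u_n|\leq C\ell_n^2$ and $(D_{x_{n+1}}f)^{-1}e_n=b_ne_{n+1}$. So $|A_ne_0|\leq C_\ell\lambda^n$, while $|A_nv|\to\infty$. Thus $E^u(\hx)=\RR e_0$, and $\angle(E^u(\hx),v)\geq C^{-1}\ell^{-2}$. Taking $\ell$ of order $\omega^{-1/2}$ gives (1).

\subsection{Charts}

The Lyapunov weights
\[
p_n=\sum_{k\geq0}e^{\chi k/2}|b_n\cdots b_{n+k-1}|,\qquad q_n=\sum_{k=0}^ne^{\chi k/2}(a_{n-k}\cdots a_{n-1})^{-1}
\]
lie in $[1,C\ell_n]$. For a small $\delta>0$, depending only on $f$, put
\[
Q_n(\xi,\eta)=\delta\ell_n^{-7}\Big(\xi\frac{e_n}{p_n}+\eta\frac{v_n}{q_n}\Big).
\]
Then $\|Q_n\|\leq C\delta\ell_n^{-5}$ and $\|Q_n^{-1}\|\leq C\delta^{-1}\ell_n^{10}$. Let $H_n$ be the inverse branch sending $x_n$ to $x_{n+1}$, written on $[-2,2]^2$ in the charts $x_n+Q_n$ and $x_{n+1}+Q_{n+1}$. For $k\geq2$ we have $\|D^kH_n\|\leq C_k\|Q_{n+1}^{-1}\|\|Q_n\|^k\leq C_k\delta$. Also $DH_n(0)=\operatorname{diag}(\tilde b_n,\tilde a_n)$, where
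\[
|\tilde b_n|=e^{7\kappa-\chi/2}(1-1/p_n)\in[C^{-1},e^{-2\chi/5}],\qquad
\tilde a_n=e^{7\kappa}(e^{\chi/2}+a_n/q_n)\in[e^{\chi/2},C].
\]

So $(H_n)$ is a uniformly hyperbolic sequence. We apply the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH95}. The points whose orbits stay in the charts form an invariant sequence of $C^\infty$ graphs over the $\xi$-axis, tangent to it at $0$. These graphs are $O(\delta)$ in $C^2$ and uniformly bounded in every $C^k$. They are the local unstable manifolds.

On these graphs, $H_n$ induces $\lambda$-contractions $\xi_n\mapsto\xi_{n+1}$, uniformly bounded in every $C^k$ and with derivatives bounded away from $0$. The series
\[
\sum_{n\geq0}\log\Big(\frac1{\tilde b_n}\frac{d\xi_{n+1}}{d\xi_n}\Big),
\]
as a function of $\xi_0$, thus converges geometrically in every $C^k$. So $\lim\xi_n/(\tilde b_0\cdots\tilde b_{n-1})$ is a coordinate on the local manifold, with uniform bounds on all its derivatives and on those of its inverse. Since $\lambda^n\|Q_n\|\|Q_n^{-1}\|\to0$, the affine parameter equals $\pm|Q_0(1,0)|$ times this coordinate. This gives (3).

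\subsection{The crossing estimate}

From now on the constants may depend on $\ell$. Straighten the graphs by subtracting them from $\eta$, and restrict the charts to $[-1,1]^2$. The $n$-th chart is $C$-Lipschitz, its inverse is $Ce^{10\kappa n}$-Lipschitz, and its image contains $B(x_n,C^{-1}e^{-10\kappa n})$. For small $\delta$, orbits in these charts satisfy
\[
|\xi_{j+1}|\leq\lambda|\xi_j|+|\eta_j|,\qquad
\eta_{j+1}=\tilde a_j\eta_j\big(1+O(\delta(|\xi_j|+|\eta_j|))\big),\qquad|\eta_{j+1}|\geq|\eta_j|/\lambda.
\]
If an orbit stays in the charts for $0\leq j\leq n$, then $|\eta_j|\leq\lambda^{n-j}$ and $|\xi_j|\leq\lambda^j+C|\eta_j|$. The errors above are therefore summable. With $\Pi_n=\tilde a_0\cdots\tilde a_{n-1}$, we get
\begin{equation}\label{eq distortion}
C^{-1}\Pi_n|\eta_0|\leq|\eta_n|\leq C\Pi_n|\eta_0|,\qquad|\xi_n|\leq\lambda^n+C|\eta_n|.
\end{equation}

Let $S$ be the set in (4). We fix a small $\e>0$, and then take $\rho_\ell$ much smaller. For $\hx\in S$, let $G_j$ be the branch of $f^{-j}$ on $B(z,1/4)$ with $G_j(x_0)=x_j$, and let $D_j=G_j(B(z,w))$. As $D_0$ meets $\gamma_\hx([-r,r])$,
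\begin{equation}\label{eq near}
d(x_j,D_j)\leq Cr\lambda^j,\qquad\forall\,j\geq0.
\end{equation}
Let $n=n(\hx)$ be the first time at which $\diam D_n\geq\e e^{-10\kappa n}$. For $j\leq n$ we have $\diam D_j\leq C\e e^{-10\kappa j}$, so $D_j$ lies in the $j$-th chart of $\hx$. In particular $n$ is finite, since a disc cannot stay in the charts forever. By decreasing $\rho_\ell$ we make $n$ as large as we need.

Divide $S$ into sets $S_G$ according to the branch $G=G_{n(\hx)}$. The stopping rule depends only on the branches used so far, so none of these branches prolongs another. They define disjoint events for $\PP_z$, and hence
\begin{equation}\label{eq prefix}
\sum_G|\det D_zG|\leq1.
\end{equation}

Fix $G$, of length $n$, and work in the charts of one element $\hx\in S_G$. On $D_0$ we have $|\eta_0|\leq Cw$. By \eqref{eq distortion}, $|\eta_n|\leq Cw\Pi_n$ on $D_n$, and
\[
\e e^{-10\kappa n}\leq\diam D_n\leq C(\lambda^n+w\Pi_n).
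\]
Since $\lambda<e^{-20\kappa}$ and $n$ is large, it follows that $w\Pi_n\geq e^{10\kappa n}\lambda^n$.

Let $\hx'$ be any element of $S_G$. It has the same sets $D_j$ as $\hx$ for $j\leq n$. By \eqref{eq near}, applied to both pasts, $x_j'$ lies in the $j$-th chart of $\hx$ for $j\leq n$, and
\[
|\eta_n(x_n')|\leq Cw\Pi_n+Ce^{10\kappa n}\lambda^n\leq Cw\Pi_n.
\]
Now \eqref{eq distortion} gives $|\eta_0(x_0')|\leq Cw$. Since also $x_0'\in B(z,3r)$, all such points $x_0'$ lie in a set of area at most $Crw$. Moreover $\sum_{j\leq n}d(x_j',G_j(z))\leq C$, so $|\det D_{x_0'}G|\leq C|\det D_zG|$. The left side of this inequality is the $\PP_{x_0'}$-probability of following the branch $G$. Therefore $\hm(S_G)\leq Crw\,|\det D_zG|$. Summing over $G$ and using \eqref{eq prefix} gives (4). \qed

\end{document}
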